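\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}\newcommand{\bB}{\mathbb B}\newcommand{\bA}{\mathbb A}
\newcommand{\fa}{\mathfrak a}\newcommand{\ph}{\varphi}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\ls}{\lesssim}
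\newcommand{\hc}{\mathrm{h.c.}}\newcommand{\op}{\mathrm{op}}\newcommand{\one}{\mathbf 1}

\title{Optimal Norm Approximation of Many-Body Dynamics\\ in the Gross-Pitaevskii Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons in $\bR^3$ in the Gross-Pitaevskii regime. The interaction is any
non-negative radial potential of finite range; hard spheres are allowed. For initial data with
the two-body correlation structure, we show that an $N$-independent Bogoliubov dynamics
approximates the many-body evolution in $L^2(\bR^{3N})$ with error $N^{-1/2}$, and that this
rate is optimal. The constant grows at most like $e^{C\sqrt{|t|}}$. We also obtain an explicit
rate for uncorrelated initial data, and optimal bounds on the depletion of the condensate for
hard spheres.
\end{abstract}

\section{Introduction}

The Gross-Pitaevskii regime describes $N$ bosons which occupy a region of size one and repel
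each other at distances of order $1/N$. Without external fields, the Hamilton operator is
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N N^2V(N(x_i-x_j))
\end{equation}
on the space $L^2_s(\bR^{3N})$ of symmetric wave functions. The potential $V\ge0$ is radial and
has compact support. Its scattering length $\fa$ is given by
\[
8\pi\fa=\inf\Big\{\int \big(2|\nabla f|^2+V|f|^2\big) : f(x)\to1\text{ as }|x|\to\infty\Big\}.
\]
If a trap is added to \eqref{eq:HN}, the ground state is a Bose-Einstein condensate in the
minimizer of the Gross-Pitaevskii functional \cite{LSY,LS}. In this scaling, Bogoliubov theory
describes the low-lying spectrum; see \cite{BBCS} for the gas on a torus.

After the trap is released, the condensate follows the equation
\begin{equation}\label{eq:GP}
i\partial_t\ph_t=-\Delta\ph_t+8\pi\fa|\ph_t|^2\ph_t,\qquad\ph_0=\ph .
\end{equation}
For reduced density matrices this was proved by Erd\H os, Schlein and Yau \cite{ESY}. Rates were
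given in \cite{P,BDS}. The optimal rate was reached in \cite{BS} and extended to $V\in L^1$ in
\cite{BK}. In \cite{ChLS}, dispersion of $\ph_t$ is used to make the bounds uniform in time, and
the coupling constant may grow like $\log N$. All these works need an integrable potential. We
know of no derivation of \eqref{eq:GP} for hard spheres.

To approximate the wave function itself, one must also follow the excitations of the condensate.
In the mean-field regime they evolve with a quadratic generator \cite{Hepp,GMM,LNS}; for long
times, see \cite{NRS,BBM}. The same holds for interactions $N^{3\beta-1}V(N^\beta x)$ with
$\beta<1$ \cite{BCS,BNNS}. The case $\beta=1$ was reached by Caraci, Oldenburg and Schlein
\cite{COS}, whose work is our starting point. For $V\in L^3$, $\ph\in H^6$ and correlated initial
data, they proved a quasi-free norm approximation with error $Ce^{ce^{c|t|}}N^{-1/8}$. They left
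open whether an explicit rate holds for uncorrelated data. The recent paper \cite{CZW} propagates
higher moments of the renormalized energy of \cite{COS} for smooth $V$. It also compares the
dynamics with a truncated cubic renormalization, whose generator still contains the interaction.
As far as we know, $N^{-1/8}$ has remained the best rate for a quasi-free approximation.

In this paper we prove the rate $N^{-1/2}$, together with a matching lower bound. We assume only
$\ph\in H^4$, and our constants depend on $V$ only through its range and scattering length. In
particular we can treat hard spheres. The optimal rate requires more moments of the number of
excitations than \cite{COS}. Under exactly the assumptions of \cite{COS} we obtain $N^{-1/4}$,
and for $\ph^{\otimes N}$ we obtain $N^{-1/8}$.

We use no cubic unitary transformation and no a priori bound on the many-body evolution. Instead,
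we construct an approximate solution. As in \cite{BDS}, we work on the Fock space with a Weyl
operator and a Bogoliubov transformation. We complete the square in the interaction, following an
idea of \cite{BFS,NNRT}, and we return to $N$ particles by a projection, as in \cite{RS,CLS}. The
approximate solution contains a three-body correction, built on a Jastrow product \cite{J}, and
two-body corrections, which we control by a Schur test familiar from point interactions
\cite{DFT}. What is left over still contains the bare potential and is not small in norm. The key
observation is that it becomes small after applying $N(H_N+N)^{-1}$, uniformly in $V$
(Lemma \ref{lm:res}). This resolvent commutes with the dynamics and is nearly a constant on our
states.

\section{Setting and Main Results}

Let $V:\bR^3\to[0,\infty]$ be measurable and radial, with $V(x)=0$ for $|x|>R_0$ and with
$\fa>0$. We define $H_N$ through its quadratic form, on the closure of the form domain. If $V$ has
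a hard core, this is a proper subspace of $L^2_s(\bR^{3N})$. On its orthogonal complement, we set
$e^{-iH_Nt}$ and all other functions of $H_N$ equal to zero.

Let $\ph\in H^4(\bR^3)$ be normalized, let $\ph_t$ solve \eqref{eq:GP}, and set
$q_t=1-|\ph_t\ra\la\ph_t|$ and $\lambda_t=\|\ph_t\|_{W^{2,\infty}}$. We write $\cC_t$ for any
quantity of the form
\[
\cC_t=C(1+|t|)\exp\Big(C\Big|\int_0^t\lambda_s\,ds\Big|\Big).
\]
By Lemma \ref{lm:GP}, $\cC_t\le C'e^{C'\sqrt{|t|}}$. If $\lambda_t$ is integrable, then $\cC_t$
grows linearly.

Let $\cF$ be the bosonic Fock space over $L^2(\bR^3)$, with vacuum $\Omega$, number operator
$\cN$ and kinetic energy $\cK=d\Gamma(-\Delta)$. We put
\[
\cM=\cN+1,\qquad \cL=\cK+\cM,\qquad \phi(g)=a^*(g)+a(g),\qquad W(g)=e^{a^*(g)-a(g)} .
\]
Excitations of the condensate live in the Fock space $\cF_{\perp\ph_t}\subset\cF$ over
$q_tL^2(\bR^3)$. Following \cite{LNSS}, we associate with $\xi\in\cF_{\perp\ph_t}$ the
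$N$-particle wave function
\[
U_{N,t}^*\xi=\sum_{n=0}^N\frac{a^*(\ph_t)^{N-n}}{\sqrt{(N-n)!}}\,\xi^{(n)} .
\]
The map $U^*_{N,t}$ is unitary from the subspace $\{\cN\le N\}$ onto $L^2_s(\bR^{3N})$.

The classical motion of the excitations is given by the Bogoliubov equation
\begin{equation}\label{eq:BdG}
i\partial_tg_t=\big(-\Delta+8\pi\fa|\ph_t|^2\big)g_t
+8\pi\fa\,q_t\big(|\ph_t|^2g_t+\ph_t^2\bar g_t\big).
\end{equation}
This is a bounded perturbation of the free equation, on $L^2$ and on $H^2$. It defines real-linear
bijections $\Theta_t:g_0\mapsto g_t$ from $q_0L^2$ to $q_tL^2$. A \emph{Bogoliubov dynamics} is a
family of unitary maps $\cU(t):\cF_{\perp\ph}\to\cF_{\perp\ph_t}$ with
\begin{equation}\label{eq:impl}
\cU(t)W(g)\,\cU(t)^*=W(\Theta_tg)\qquad\text{for all }g\perp\ph .
\end{equation}
Such maps are unique up to phases, preserve quasi-free states, and depend only on $\fa$ and $\ph$.
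For $\xi\in\cF_{\perp\ph}$ and a phase $\theta_N(t)$, we want to estimate
\[
\delta_N(t;\xi)=\big\|e^{-iH_Nt}U_{N,0}^*\xi-e^{-i\theta_N(t)}U_{N,t}^*\,\cU(t)\xi\big\| .
\]

It remains to describe the correlations in the initial data. For a symmetric kernel
$k\in L^2(\bR^6)$, let
\[
T(k)=\exp\Big(\frac12\int k(x,y)a_x^*a_y^*\,dxdy-\hc\Big).
\]
We fix a smooth radial function $0\le\chi\le1$, with $\chi(x)=1$ for $|x|\le1$ and $\chi(x)=0$
for $|x|\ge2$, and define
\[
k_t(x,y)=-\fa\,\frac{\chi(x-y)}{|x-y|}\,\ph_t(x)\ph_t(y).
\]
We call a symmetric kernel $\eta$ \emph{admissible} if $\eta=(q_0\otimes q_0)\eta$ and
$\eta-k_0\in H^2(\bR^6)$. An example is $\eta=(q_0\otimes q_0)k_0$.

\begin{theorem}\label{th:main}
Let $V$ and $\ph$ be as above. There exist a Bogoliubov dynamics $\cU(t)$ and phases
$\theta_N(t)$ such that
\begin{equation}\label{eq:main}
\delta_N\big(t;T(\eta)\xi\big)\le\frac{\cC_t}{\sqrt N}\,\big(1+\|\eta-k_0\|_{H^2}\big)\,
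\big\|\cM^3\cL\,\xi\big\|
\end{equation}
for all $N$, all $t\in\bR$, all admissible $\eta$ and all $\xi\in\cF_{\perp\ph}$. The constant in
$\cC_t$ depends only on $\fa$, $R_0$, $\ph$ and an upper bound for $\|\eta\|_2$.
\end{theorem}

{\it Remark.} The right side is finite if $\xi$ is a finite sum of $n$-particle functions in
$H^2$. It is also finite if $\xi=T(k)\Omega$ with $k\in(q_0\otimes q_0)H^2(\bR^6)$. States of the
latter type are the ones proposed in \cite{COS} as approximations of trapped ground states.

\medskip
The estimate extends to other classes of data. Recall that the main theorem of \cite{COS} concerns
$V\in L^3$ and the excitation vectors $e^{B_0}\xi_N$. Here $\xi_N\in\cF_{\perp\ph}$ is normalized,
has at most $N$ particles, and satisfies $\la\xi_N,(\cK^2+\cN^6)\xi_N\ra\le C$. The operator
$e^{B_0}$ is a generalized Bogoliubov transformation, recalled in Section \ref{sec:cor}.

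\begin{cor}\label{cor}
With $\cU(t)$ and $\theta_N(t)$ as in Theorem \ref{th:main}, the following statements hold.
\begin{itemize}
\item[i)] Under the assumptions of \cite[Theorem 2.2]{COS}, we have
$\delta_N(t;e^{B_0}\xi_N)\le\cC_tN^{-1/4}$.
\item[ii)] For the product state $\ph^{\otimes N}=U_{N,0}^*\Omega$, we have
$\delta_N(t;\Omega)\le\cC_tN^{-1/8}$.
\item[iii)] For every $\xi\in\cF_{\perp\ph}$, we have $\delta_N(t;\xi)\to0$ as $N\to\infty$.
\item[iv)] If $\eta$ is admissible and $\|\cM^3\cL\xi\|<\infty$, then in
$e^{-iH_Nt}U_{N,0}^*T(\eta)\xi$ the expected number of particles orthogonal to $\ph_t$ is at most
$\cC_t$, with a constant depending on $\eta$ and $\xi$.
\end{itemize}
\end{cor}

{\it Remark.} Part ii) answers the question raised after \cite[Theorem 2.2]{COS}. Part iv) derives
\eqref{eq:GP} for hard spheres, for this class of data, with the rate $1/N$ for the depletion. We
do not claim that the exponents in i) and ii) are optimal, and we do not obtain a bound that is
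uniform in time.

\medskip
The rate in Theorem \ref{th:main} cannot be improved for any $V$ or $\ph$. We call a vector
\emph{even} if it is fixed by $(-1)^\cN$. The maps $T(\eta)$ and $\cU(t)$ preserve even vectors,
as does every evolution with a purely quadratic generator, whether or not it depends on $N$.

\begin{theorem}\label{th:lower}
Let $V$ and $\ph$ be as above and let $\eta=(q_0\otimes q_0)k_0$. There is $t_0>0$ with the
following property. For every $0<|t|<t_0$ there is an even, normalized, quasi-free
$\xi\in\cF_{\perp\ph}$ with $\|\cM^3\cL\xi\|<\infty$ and
\[
\liminf_{N\to\infty}\ \sqrt N\inf_{\zeta\in\cF_{\perp\ph_t}\ \mathrm{even}}
\big\|e^{-iH_Nt}U_{N,0}^*T(\eta)\xi-U_{N,t}^*\zeta\big\|>0 .
\]
\end{theorem}

\section{Fluctuation Dynamics}\label{sec:fluct}

General potentials will be reached by monotone approximation. In this section, in Sections
\ref{sec:corr} and \ref{sec:gen} and in the appendix, we therefore assume that $V$ is
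\emph{bounded} and that its scattering length $\fa(V)$ satisfies $|\fa(V)-\fa|\le1/N$. We may
assume that $N$ is large, depending on $R_0$. The symbol $\ls$ denotes an inequality up to a
constant independent of $V$, $N$ and $t$. We often drop the index $t$.

Let $J$ be complex conjugation. For a quadratic operator
$d\Gamma(A)+\frac12\int(M(x,y)a_x^*a_y^*+\hc)$, we call the real-linear map $-i(A+MJ)$ its
\emph{symbol} and $\|A\|_\op+\|M\|_2$ its \emph{size}. The evolution generated by the operator
maps $W(g)$ to $W(g_t)$, where $g_t$ is the flow generated by the symbol. A quadratic operator
$\mathbb Q$ of size one satisfies
\begin{equation}\label{eq:quad}
\|\cM^j\mathbb Q\zeta\|\ls\|\cM^{j+1}\zeta\|,\qquad
\|[\cM^j,\mathbb Q]\zeta\|\ls\|\cM^j\zeta\| .
\end{equation}
With $K=kJ$, we have $T(k)W(g)T(k)^*=W(e^Kg)$. From \eqref{eq:quad} and Gr\"onwall's lemma we
obtain, for $k,k'$ in a bounded subset of $L^2$,
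\begin{equation}\label{eq:T}
\|\cM^jT(k)\zeta\|\ls\|\cM^j\zeta\|,\qquad
\|\cM^j(T(k)-T(k'))\zeta\|\ls\|k-k'\|_2\|\cM^{j+1}\zeta\| .
\end{equation}

We first explain how we pass from $\cF$ to $N$ particles. Let $W_t=W(\sqrt N\ph_t)$, let $P_n$ be
the projection onto $\{\cN=n\}$, and set
\[
\cP_t=c_NP_NW_t,\qquad c_N=\|P_NW_t\Omega\|^{-1}\ls N^{1/4}.
\]
We identify $\cF$ with $L^2(\bR;\cF_{\perp\ph_t})$, so that $\phi(\ph_t)$ is multiplication by the
variable $y\in\bR$. If $\Omega_0(y)$ is the vacuum of the mode $\ph_t$, then
$\zeta\in\cF_{\perp\ph_t}$ corresponds to $\Omega_0(y)\zeta$. We define
$\Pi_t\zeta=\zeta(0)/\Omega_0(0)\in\cF_{\perp\ph_t}$. By the one-dimensional Sobolev inequality,
$\|\cM^j\Pi_t\zeta\|\ls\|\cM^{j+1/2}\zeta\|$.

\begin{lemma}\label{lm:P}
For $n\le N$ and $\zeta\in\cF$, we have
\[
c_N\|P_nW_t\zeta\|\ls\|\cM^{1/2}\zeta\|,\qquad
\|\cP_t\zeta-U_{N,t}^*\Pi_t\zeta\|\ls N^{-1/2}\|\cM^3\zeta\| .
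\]
\end{lemma}
\begin{proof}
Let $\Psi=W_t\zeta$ and $\Psi'=W_ta(\ph)\zeta=(a(\ph)-\sqrt N)\Psi$. Then
\[
\|P_n\Psi\|\le\sqrt{(n+1)/N}\,\|P_{n+1}\Psi\|+N^{-1/2}\|P_n\Psi'\| .
\]
We iterate this $j\le\sqrt N$ times. The products of the prefactors stay bounded, so
Cauchy-Schwarz gives $\|P_n\Psi\|\ls\|P_{n+j}\Psi\|+N^{-1/4}\|\Psi'\|$. For some such $j$ we have
$\|P_{n+j}\Psi\|\le N^{-1/4}\|\zeta\|$. This proves the first bound.

On the $n$-particle sector of $\cF_{\perp\ph_t}$ with $n\le N$, the map $\cP_t$ equals
$U^*_{N,t}$ times $(N!/((N-n)!N^n))^{1/2}$. This factor differs from one by at most $n/\sqrt N$.
For $n>N$, both maps vanish. Next, $\zeta-\Pi_t\zeta$ vanishes at $y=0$, so it equals
$\phi(\ph)\zeta'$ for some $\zeta'$. Hardy's inequality, applied to $\zeta'$ and its derivatives
in $y$, gives $\|\cM^{3/2}\zeta'\|\ls\|\cM^2(\zeta-\Pi_t\zeta)\|\ls\|\cM^3\zeta\|$. Since
$W_t^*(\cN-N)W_t=\sqrt N\phi(\ph)+\cN$, we have
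$\cP_t\phi(\ph)\zeta'=-N^{-1/2}\cP_t\,\cN\zeta'$. The first bound completes the proof.
\end{proof}

Let $V_N=N^2V(N\cdot)$ and let $\cH_N=\cK+\frac12\int V_N(x-y)a_x^*a_y^*a_xa_y$, so that
$P_N\cH_N=H_NP_N$. Let $f_0$ solve $(-2\Delta+V)f_0=0$ with $f_0\to1$ at infinity. We set
\[
w(x)=\chi(x)(1-f_0(Nx)),\qquad f=1-w,\qquad \mu=NV_Nf,
\]
\[
F_{xy}=N\ph_t(x)\ph_t(y),\qquad k_{N,t}(x,y)=-w(x-y)F_{xy},\qquad T_{N,t}=T(k_{N,t}).
\]
In integrals over $x$ and $y$, the functions $V_N,f,w,\mu$ are evaluated at $x-y$. With $p$ and
$\sigma$ defined by $e^{k_NJ}=1+p+\sigma J$, we have
\[
c_x:=T_N^*a_xT_N=a_x+d_x,\qquad d_x=\int\big(p(x,y)a_y+\sigma(x,y)a_y^*\big)dy .
\]
The square in the interaction will be completed with the operator
\begin{equation}\label{eq:X}
X_{xy}=T_N^*\big(W_t^*a_xa_yW_t-fF_{xy}\big)T_N=a_xa_y+Y_{xy}+Z_{xy},
\end{equation}
where
\[
Y_{xy}=\sqrt N\big(\ph(x)c_y+\ph(y)c_x\big),\qquad
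Z_{xy}=d_xa_y+d_ya_x+d_xd_y+(\sigma-k_N)(x,y).
\]
Finally, we define
\[
\cW=\frac12\int V_N\big(X_{xy}^*X_{xy}-fY_{xy}^*Y_{xy}\big)dxdy,\qquad
E_N=N\int\big(|\nabla\ph_t|^2+4\pi\fa|\ph_t|^4\big).
\]
The number $E_N$ does not depend on $t$. Operator identities are understood on the space $\cD$ of
vectors with $\|\cM^j\cL\zeta\|<\infty$ for all $j$. Since $V$ is bounded, $k_{N,t}$ and
$\dot k_{N,t}$ belong to $H^2(\bR^6)$ for fixed $N$, and $W_t$ and $T_{N,t}$ preserve $\cD$.

The next proposition, proved in Section \ref{sec:gen}, identifies the generator of the
fluctuations.

\begin{prop}\label{prop:gen}
There are quadratic operators $\bB(t)$, independent of $N$ and $V$, such that $\bB(t)$ and
$\dot\bB(t)$ have size at most $C\lambda_t$ and the following holds.
\begin{itemize}
\item[i)] If $g_t'$ follows the flow of the symbol of $\cK+\bB(t)$, then $g_t=e^{k_tJ}g'_t$ solves
\begin{equation}\label{eq:lin}
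i\partial_tg_t=-\Delta g_t+16\pi\fa|\ph_t|^2g_t+8\pi\fa\ph_t^2\bar g_t .
\end{equation}
\item[ii)] There is a real function $\theta_N$, with $\theta_N(0)=0$ and
$|\dot\theta_N+N\la\ph,i\dot\ph\ra-E_N|\ls1$, such that
\[
(\cH_N-i\partial_t)W_tT_{N,t}=W_tT_{N,t}\big(\dot\theta_N+\cK+\bB+\cW+\cE-i\partial_t\big),
\]
where
$\|\cM^{1/2}\cE\zeta\|\ls\min\big\{N^{-1/2}\|\cM^{1/2}\cL\zeta\|,\|\cM^{3/2}\zeta\|\big\}$.
\end{itemize}
\end{prop}

The operator $\cW$ is not small. We compensate for it by correcting the vector on which it acts.
For a symmetric, vector-valued function $m(x,y)$, we write
\[
m^z(x)=m(x+z/2,x-z/2),\qquad |m|_*=\sup_{|z|\le R_0/N}\|m^z\|,
\]
where $\|m^z\|$ is the $L^2$-norm in $x$. We also set
\[
\Sigma(v)=\|\cM^3\cL v\|+N^{-1/2}\|\cM^{7/2}\cL v\| .
\]
The following proposition is proved in Section \ref{sec:corr}.

\begin{prop}\label{prop:corr}
There are linear maps $\cS_t:\cD\to\cD$, differentiable in $t$, with
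\begin{equation}\label{eq:S}
\|\cM^{1/2}\cS_tv\|+\|\cM^{1/2}\dot\cS_tv\|\ls
N^{-1/2}\|\cM^2v\|+N^{-1}\|\cM^{5/2}\cL v\|
\end{equation}
and with the following property. For $v\in\cD$ and $\zeta=\cS_tv$, there are a vector $e$ and a
symmetric function $m$ such that
\begin{equation}\label{eq:corr}
\cK\zeta+\cW(v+\zeta)=e+\frac12\int V_NX_{xy}^*\,m(x,y)\,dxdy
\end{equation}
and
\[
\|\cM^{3/2}\zeta\|+\|\cM^{1/2}e\|+|\cM^{1/2}m|_*\ls N^{-1/2}\Sigma(v).
\]
\end{prop}

The last term in \eqref{eq:corr} contains $V_N$ without a factor $f$. To handle it, we introduce
$\cR=(E_N+N)(H_N+N)^{-1}$, which satisfies $\|\cR\|\ls1$.

\begin{lemma}\label{lm:res}
If $m(x,y)$ is symmetric and takes values in $L^2_s(\bR^{3(N-2)})$, then
\[
\Big\|\cR\int V_N\,a_x^*a_y^*\,m(x,y)\,dxdy\Big\|\ls|m|_* .
\]
\end{lemma}
\begin{proof}
Write $V_{ij}=V_N(x_i-x_j)$, and let $m_{ij}$ be $m(x_i,x_j)$ as a function of the remaining
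variables. The integral equals $2(N(N-1))^{-1/2}\sum_{i<j}V_{ij}m_{ij}$. Hence it suffices to show
that $\Psi=(H_N+N)^{-1}\sum_{i<j}V_{ij}m_{ij}$ satisfies $\|\Psi\|\ls|m|_*$. By the Feynman-Kac
formula,
\[
\Psi=\mathbb E\int_0^\infty ds\sum_{i<j}e^{-\int_0^s\sum_{k<l}V_{kl}}\,V_{ij}\;e^{-Ns}m_{ij},
\]
where all functions are evaluated along a Brownian path. The weight in front of $e^{-Ns}m_{ij}$
has total mass at most one. By Cauchy-Schwarz we obtain the pointwise bound
\[
|\Psi|^2\le(H_N+2N)^{-1}\sum_{i<j}V_{ij}|m_{ij}|^2 .
\]
Let $g=2N(-2\Delta+V_N+2N)^{-1}1$ on $\bR^3$. Removing all potentials but one increases the kernel
of the resolvent, so $2N(H_N+2N)^{-1}1\le g(x_i-x_j)$. Integrating the pointwise bound gives
\[
\|\Psi\|^2\le\frac1{2N}\sum_{i<j}\int V_{ij}\,g(x_i-x_j)|m_{ij}|^2\le N|m|_*^2\int V_Ng .
\]
We have $0\le g\le1$ and $V_Ng=2\Delta g+2N(1-g)$. Testing this equation with $\chi(Nx/R_0)$ gives
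$\int V_Ng\ls1/N$.
\end{proof}

\section{Quadratic evolution and proof of Theorem \ref{th:main}}

\begin{prop}\label{prop:quad}
The operators $\cK+\bB(t)$ generate a unitary evolution $\cU_2(t)$ on $\cF$. Let $\eta$ be
admissible, let $\xi\in\cD$, and set $v_t=\cU_2(t)T(k_0)^*T(\eta)\xi$. Then, for every $j\ge0$,
\begin{equation}\label{eq:prop}
\|\cM^j\cL v_t\|+\|\cM^j\dot v_t\|\le
C_j\,e^{C_j|\int_0^t\lambda_sds|}\,\big(1+\|\eta-k_0\|_{H^2}\big)\|\cM^j\cL\xi\| .
\end{equation}
Moreover, the map
\[
\cU(t)=\Pi_tT(k_t)\,\cU_2(t)\,T(k_0)^*,
\]
defined on $\cF_{\perp\ph}\cap D(\cM^{1/2})$, commutes with $(-1)^\cN$ and satisfies
$\cU(t)W(g)=W(\Theta_tg)\,\cU(t)$ for $g\perp\ph$.
\end{prop}
\begin{proof}
We first consider $t=0$. Let $r=\eta-k_0$, $k^s=\eta-sr$, $K^s=k^sJ$ and
$v^s=T(k^s)^*T(\eta)\xi$, for $s\in[0,1]$. Up to a bounded phase, $v^s$ evolves with the quadratic
generator whose symbol is $\int_0^1e^{-uK^s}rJe^{uK^s}du$. This generator has bounded size. By
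Lemma \ref{lm:k}, $\|\Delta K^s\|_\op+\|K^s\Delta\|_\op\ls1+\|r\|_{H^2}$. Expanding the
exponentials, we see that the commutator of the generator with $\cK$ has size
$\ls1+\|r\|_{H^2}$. Gr\"onwall's lemma and \eqref{eq:quad}, applied to $\cM^{j+1}v^s$ and then to
$\cM^j\cK v^s$, give $\|\cM^j\cL v_0\|\ls(1+\|r\|_{H^2})\|\cM^j\cL\xi\|$.

Next, we replace $\bB$ by its compression to $\{\cN\le L\}$. This is a bounded perturbation of
$\cK$ of class $C^1$ in time, so the evolution exists. By \eqref{eq:quad}, the norms
$\|\cM^jv_t\|$ grow at most at the rate $C_j\lambda_t$. The derivative $\dot v_t$ solves the same
equation with the source $\dot\bB v_t$, and $\cK v_t=i\dot v_t-\bB v_t$. This gives
\eqref{eq:prop}, uniformly in $L$. By these bounds and Duhamel's formula, the evolutions converge
as $L\to\infty$.

Finally, let $g_t=\Theta_tg$ with $g\perp\ph$. The function $i\ph_t$ solves \eqref{eq:lin}. Hence
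so does $g_t+is_t\ph_t$, if $s_0=0$ and
$\dot s_t=-16\pi\fa\,\mathrm{Re}\la|\ph_t|^2\ph_t,g_t\ra$. By Prop.~\ref{prop:gen} i),
conjugation with $T(k_t)\cU_2(t)T(k_0)^*$ maps $W(g)$ to $W(g_t)e^{is_t\phi(\ph_t)}$. The
intertwining relation follows because $\Pi_t$ commutes with $W(g_t)$ and
$\Pi_te^{is\phi(\ph_t)}=\Pi_t$. All factors of $\cU(t)$ commute with $(-1)^\cN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We begin with a bounded potential, as in Section \ref{sec:fluct}, and with a vector
$\xi\in\cD\cap\cF_{\perp\ph}$ having at most $N$ particles. Let $v_s$ be as in
Prop.~\ref{prop:quad}. Fix $t$, and let $\Sigma$ be the supremum of $\Sigma(v_s)$ over all $s$
within distance one of the interval between $0$ and $t$. Since $\Sigma(\xi)\ls\|\cM^3\cL\xi\|$,
the quantity
\[
\varepsilon=(1+|t|)N^{-1/2}\Sigma
\]
is bounded by the right side of \eqref{eq:main}.

\emph{Step 1: the approximate solution.} To gain regularity in time, we set
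$\bar v_s=\sqrt N\int_s^{s+N^{-1/2}}v_u\,du$. Then
\[
\Sigma(\bar v_s)\le\Sigma,\qquad\Sigma(\partial_s\bar v_s)\le2\sqrt N\,\Sigma,\qquad
\|\cM^3\partial_s\bar v_s\|\ls\Sigma .
\]
Since $\dot\bB$ has bounded size, we also have
\[
\|\cM^{1/2}(\bar v_s-v_s)\|+\|\cM^{1/2}(\cK+\bB(s)-i\partial_s)\bar v_s\|\ls N^{-1/2}\Sigma .
\]
Let $\zeta_s=\cS_s\bar v_s$. By \eqref{eq:S},
$\|\cM^{1/2}\partial_s\zeta_s\|\ls N^{-1/2}\Sigma$. We define
\[
\Phi_s=e^{-i\theta_N(s)}\,\cP_sT_{N,s}(\bar v_s+\zeta_s).
\]
Lemma \ref{lm:P}, the bound \eqref{eq:T} and $\|k_{N,s}-k_s\|_2\ls N^{-1/2}$ (Lemma \ref{lm:k})
imply
\begin{equation}\label{eq:close}
\big\|\Phi_s-e^{-i\theta_N(s)}U_{N,s}^*\,\cU(s)T(\eta)\xi\big\|\ls N^{-1/2}\Sigma .
\end{equation}

\emph{Step 2: the residual.} By Props.~\ref{prop:gen} and \ref{prop:corr},
\[
(H_N-i\partial_s)\Phi_s=e^{-i\theta_N}\,\cP_sT_{N,s}\Big[e'+\frac12\int V_NX^*_{xy}m(x,y)\Big],
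\]
where
$e'=e+(\cK+\bB-i\partial_s)\bar v+\cE\bar v+(\bB+\cE-i\partial_s)\zeta$. The bounds above give
$\|\cM^{1/2}e'\|\ls N^{-1/2}\Sigma$. By \eqref{eq:X},
\[
\cP_sT_N\int V_NX_{xy}^*m=\int V_Na_x^*a_y^*\,c_NP_{N-2}W_sT_Nm
-\cP_sT_N\int\mu\,\overline{\ph(x)\ph(y)}\,m .
\]
We apply Lemma \ref{lm:res} to the first term on the right. In the second, we use Cauchy-Schwarz
at fixed $x-y$ and $\int\mu\ls1$. With Lemma \ref{lm:P} and
$|\cM^{1/2}m|_*\ls N^{-1/2}\Sigma$, we conclude that
\begin{equation}\label{eq:resid}
\|\cR(H_N-i\partial_s)\Phi_s\|\ls N^{-1/2}\Sigma .
\end{equation}
Since $\cR$ commutes with $H_N$, Duhamel's formula gives
$\|\cR\Phi_t-e^{-iH_Nt}\cR\Phi_0\|\ls\varepsilon$.

\emph{Step 3: removal of the resolvent.} We have
\begin{equation}\label{eq:dW}
W_s^*\,i\dot W_s=\sqrt N\phi(i\dot\ph)+N\la\ph,i\dot\ph\ra .
\end{equation}
With the bound on $\dot\theta_N$ in Prop.~\ref{prop:gen}, this yields
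$\|(i\partial_s-E_N)\Phi_s\|\ls\sqrt N\,\Sigma$. Together with \eqref{eq:resid}, we find
\[
\|\Phi_s-\cR\Phi_s\|=\frac{\|\cR(H_N-E_N)\Phi_s\|}{E_N+N}\ls N^{-1/2}\Sigma .
\]
Let $\psi_N=U^*_{N,0}T(\eta)\xi$. Using \eqref{eq:close} at $s=0$ and at $s=t$, we arrive at
\begin{equation}\label{eq:two}
\|\cR\psi_N-\psi_N\|\ls\varepsilon,\qquad
\big\|e^{-iH_Nt}\cR\psi_N-e^{-i\theta_N(t)}U_{N,t}^*\,\cU(t)T(\eta)\xi\big\|\ls\varepsilon .
\end{equation}

\emph{Step 4: general potentials.} Fix $N$ and $t$. The scattering lengths of $\min(V,j)$ increase
to $\fa$, so \eqref{eq:two} holds for these potentials when $j$ is large, with constants
independent of $j$. By monotone convergence of forms \cite{Si}, the corresponding resolvents
converge strongly to the resolvent of $H_N$, extended by zero. The same then holds for all
continuous functions of the Hamiltonians that vanish at infinity. Only such functions appear in
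\eqref{eq:two}. Along a subsequence, which does not depend on $\xi$ or $\eta$, the factors
$e^{-i\theta_N(t)}$ converge as well. Hence \eqref{eq:two} holds for $V$, and it implies
\eqref{eq:main} for the vectors $\xi$ considered so far.

\emph{Step 5: conclusion.} Letting $N\to\infty$ in \eqref{eq:two} shows that
$\|\cU(t)T(\eta)\xi\|=\|\xi\|$. The vectors $T(\eta)\xi$, with $\xi$ as above, are dense in
$\cF_{\perp\ph}\cap D(\cM^{1/2})$ for the graph norm, in which $\cU(t)$ is continuous. Thus
$\cU(t)$ extends to an isometry. Its range is invariant under all Weyl operators on
$\cF_{\perp\ph_t}$, so $\cU(t)$ is unitary and satisfies \eqref{eq:impl}. For general $\xi$, we
apply the estimate to $\one(\cN\le N)\xi$ and use $\|\one(\cN>N)\xi\|\le N^{-1}\|\cM\xi\|$.
\end{proof}

\section{Other initial data: proof of Corollary \ref{cor}}\label{sec:cor}

We use repeatedly that $|\delta_N(t;\xi)-\delta_N(t;\xi')|\le2\|\xi-\xi'\|$.

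i) In \cite{COS}, $B_0=\frac12\int\eta_N(x,y)b_x^*b_y^*-\hc$, with $b_x=(1-\cN/N)_+^{1/2}a_x$. By
\cite[Appendix A]{COS}, $\|\eta_N-\eta\|_2\ls N^{-1/2}$, where
\[
\eta=-(q_0\otimes q_0)\,\omega(x-y)\ph(x)\ph(y),\qquad
\omega(x)=\fa\Big(\frac1{|x|}-\frac3{2\ell}+\frac{x^2}{2\ell^3}\Big)\one(|x|\le\ell),
\]
and $\ell>0$ is fixed. The function $\omega-\fa\chi/|x|$ is of class $C^{1,1}$ with compact
support, and the projections only add finite-rank kernels in $H^2$. So $\eta$ is admissible. On a
vector $\zeta$, the generators of $e^{B_0}$ and $T(\eta)$ differ by at most
$CN^{-1/2}\|\cM^2\zeta\|$. Duhamel's formula and \eqref{eq:T} give
$\|e^{B_0}\xi_N-T(\eta)\xi_N\|\ls N^{-1/2}$. Now let $\xi'=\one(\cM\le N^{1/12})\xi_N$. Then
$\|\xi_N-\xi'\|\ls N^{-1/4}$ and $\|\cM^3\cL\xi'\|\ls N^{1/4}$. The claim follows from
\eqref{eq:main}.

ii) For $L\ge1$, let $\eta^L=(q_0\otimes q_0)\big(\chi(L(x-y))k_0\big)$. This kernel is
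admissible, with $\|\eta^L\|_2\ls L^{-1/2}$ and $\|\eta^L-k_0\|_{H^2}\ls L^{3/2}$. Therefore
\[
\delta_N(t;\Omega)\le2\|T(\eta^L)\Omega-\Omega\|+\delta_N(t;T(\eta^L)\Omega)
\le CL^{-1/2}+\cC_tL^{3/2}N^{-1/2},
\]
and we choose $L=N^{1/4}$.

iii) The vectors $T(\eta)\xi$ for which the right side of \eqref{eq:main} is finite are dense in
$\cF_{\perp\ph}$.

iv) The operator $d\Gamma(q_t)$ is bounded by $N$ on $L^2_s(\bR^{3N})$. Its expectation is
therefore at most $2\|\cN^{1/2}\cU(t)T(\eta)\xi\|^2+2N\delta_N(t;T(\eta)\xi)^2$. We conclude with
\eqref{eq:prop} and \eqref{eq:main}. \qed

\section{Optimality of the rate: proof of Theorem \ref{th:lower}}

The many-body evolution conserves the distribution of the total momentum. The Bogoliubov dynamics
does not conserve the momentum of the excitations. We show that this forces an odd component of
order $N^{-1/2}$. In this section, constants may depend on $t$ and $\xi$.

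Let $D=-i\partial_1-\la\ph_t,-i\partial_1\ph_t\ra$, where $\partial_1$ is the derivative in the
first coordinate direction. By momentum conservation for \eqref{eq:GP}, $D$ does not depend on
$t$. We set $\cA_t=d\Gamma(q_tDq_t)$ and $\xi_t=\cU(t)T(\eta)\xi$. For $\xi\in\cD$ we have
$\|\cM^{1/2}\cA_t\xi_t\|<\infty$. Indeed, $\cA_t$ commutes with $\Pi_t$ and differs from
$d\Gamma(D)$ by an operator of finite size. Moreover, the commutator of $d\Gamma(D)$ with the
generator of $T(k_t)$ has finite size, because $(\nabla_x+\nabla_y)k_t\in L^2$. The claim then
follows from \eqref{eq:prop}.

\emph{Step 1: choice of the data.} We show that $\xi$ can be chosen so that
\begin{equation}\label{eq:noncons}
\la\xi_t,\cA_t\xi_t\ra\ne\la\xi_0,\cA_0\xi_0\ra .
\end{equation}
There is a ball on which $\partial_1|\ph|^2<0$. Let $g\ne0$ be smooth, supported in this ball, and
orthogonal to $\ph$ and $D\ph$. Then $Dg\perp\ph$, and $g_t=\Theta_tg$ satisfies
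\[
\frac d{dt}\la g_t,Dg_t\ra\Big|_{t=0}=-16\pi\fa\int|g|^2\,\partial_1|\ph|^2
+16\pi\fa\,\mathrm{Im}\la Dg,\ph^2\bar g\ra .
\]
The first term is positive, and the second changes sign when $g$ is replaced by $ig$. We may
therefore assume that $\la g_t,Dg_t\ra\ne\la g,Dg\ra$ for $0<|t|<t_0$. For $\alpha>0$, we define
$\xi$ by
\[
T(\eta)\xi=e^{-i\alpha\phi(ig)^2/2}\,T(\eta)\Omega .
\]
Then $\xi=e^{-i\alpha\phi(ig')^2/2}\Omega$, with $g'=e^{-\eta J}g\in q_0H^2$. So $\xi$ is even and
quasi-free, and it belongs to $\cD$. By \eqref{eq:impl},
$\xi_t=e^{-i\alpha\phi(ig_t)^2/2}\,\cU(t)T(\eta)\Omega$. Conjugation with this exponential shifts
$a_x$ by $\alpha g_t(x)\phi(ig_t)$. Hence
\[
\la\xi_t,\cA_t\xi_t\ra=\alpha^2\|g'\|^2\la g_t,Dg_t\ra+O(\alpha)\qquad\text{as }\alpha\to\infty,
\]
and \eqref{eq:noncons} holds if $\alpha$ is large enough.

\emph{Step 2: the odd component.} Let $P=N^{-1/2}\sum_{j=1}^ND_j$. On the subspace $\{\cN\le N\}$
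of $\cF_{\perp\ph_t}$, we have
\[
P_t':=U_{N,t}PU_{N,t}^*=\phi_N+N^{-1/2}\cA_t,\qquad
\phi_N=a^*(D\ph_t)\sqrt{1-\cN/N}+\hc
\]
Let $z=\one(\cN\le N)\xi_t$ and $|s|\le1$. Duhamel's formula reads
\[
e^{isP_t'}z=e^{is\phi_N}z+\frac i{\sqrt N}\int_0^se^{i(s-u)P_t'}\cA_te^{iu\phi_N}z\,du .
\]
The operators $\phi_N$, $[\cN,\phi_N]$ and $[\cA_t,\phi_N]$ are bounded relative to $\cM^{1/2}$,
uniformly in $N$. Therefore $\|P_t'z\|\le C$ and $\|\cA_te^{iu\phi_N}z-\cA_tz\|\le C|u|$. Since
$z$ is even, $\sin(s\phi_N)z$ is odd. It follows that the even part of $\sin(sP_t')z$ has norm
$O(N^{-1/2})$, and that
\[
\la z,\sin(sP_t')z\ra=sN^{-1/2}\la z,\cA_tz\ra+O(s^2N^{-1/2}).
\]
Let $\psi_{N,t}=e^{-iH_Nt}U_{N,0}^*T(\eta)\xi$. By Theorem \ref{th:main},
$e^{i\theta_N(t)}U_{N,t}\psi_{N,t}=z+O(N^{-1/2})$. Let $\beta_N$ be the norm of the odd part of
this vector; it equals the infimum in the statement of the theorem. We obtain
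\[
\big|\la\psi_{N,t},\sin(sP)\psi_{N,t}\ra-sN^{-1/2}\la z,\cA_tz\ra\big|
\le2\beta_N+Cs^2N^{-1/2}+CN^{-1}.
\]
At time zero, the same estimate holds with $\beta_N=0$. This includes the case of a hard core:
there $\psi_{N,0}$ differs from $U^*_{N,0}T(\eta)\xi$ by an orthogonal component of norm
$O(N^{-1/2})$, in a subspace invariant under $P$. The expectation of $\sin(sP)$ does not depend on
time. Subtracting the two estimates gives
\[
2\liminf_{N\to\infty}\sqrt N\beta_N\ge
|s|\,\big|\la\xi_t,\cA_t\xi_t\ra-\la\xi_0,\cA_0\xi_0\ra\big|-Cs^2 .
\]
By \eqref{eq:noncons}, the right side is positive for small $s\neq0$. \qed

\section{Control of correlations and proof of Prop.~\ref{prop:corr}}\label{sec:corr}

All maps in this section change the number of particles by a bounded amount. Each estimate
therefore remains true with a power of $\cM$ inserted on both sides.

We start with the two-body correction. We regard $b\in L^2(\bR^3;\cF)$ also as a function of two
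points, through $b(x,y)=b(\frac{x+y}2)$. On $L^2(\bR^3;\cF)$ we define
$\kappa=(1+\cK-\frac12\Delta_x)^{1/2}$ and
\[
Gb=-\frac12(\cK+1)^{-1}\int V_Nf\,a_x^*a_y^*\,b(x,y)\,dxdy .
\]
We write $aa\zeta$ for the function $(x,y)\mapsto a_xa_y\zeta$, and similarly $Y\zeta$, $Z\zeta$.

\begin{lemma}\label{lm:G}
We have
\[
\|Gb\|\ls N^{-1}\|\cM b\|,\qquad\|\cK^{1/2}Gb\|\ls N^{-1/2}\|\cM b\|,\qquad
|aaGb+wb|_*\ls N^{-1}\|\cM^{3/2}\kappa b\| .
\]
\end{lemma}
\begin{proof}
Let $b$ take values in the sector with $n-2$ particles. Then
\[
\sqrt{n(n-1)}\,Gb=-\sum_{i<j}\Psi_{ij},\qquad\Psi_{ij}=(\cK+1)^{-1}(V_Nf)(x_i-x_j)\,b_{ij},
\]
where $b_{ij}$ is $b(x_i,x_j)$ as a function of the remaining variables. The first two bounds
follow from $\|(1-2\Delta)^{-1}V_Nf\|_2\ls\|V_Nf\|_1\ls N^{-1}$ and
$\la V_Nf,(-2\Delta)^{-1}V_Nf\ra=\int V_Nfw\ls N^{-1}$.

For the third bound, we must evaluate $-\sum\Psi_{ij}$ at a fixed value of $z=x_1-x_2$. Since
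$\cK+1=-2\Delta_z+\kappa^2$, we have
\[
\Psi_{12}(z)=\int\frac{e^{-\kappa|z-z'|/\sqrt2}}{8\pi|z-z'|}\,(V_Nf)(z')\,dz'\;b .
\]
Replacing the exponential by one gives $w(z)b$ for $|z|\le1$, with an error of norm
$\ls N^{-1}\|\kappa b\|$.

Now let $\{i,j\}\neq\{1,2\}$ and $z'=x_i-x_j$. We complete $z,z'$ to linear coordinates, using the
centre of mass of the three particles if the pairs overlap, and the two midpoints if they are
disjoint. Then $b_{ij}$ is a function $\beta$ of the remaining coordinates and of $z\pm z'/2$ (in
the first case) or $z$ (in the second). Let $l,l'$ be the momenta dual to $z,z'$. The symbol of
$\cK$ is at least $c(l^2+l'^2)$, and $|\widehat{V_Nf}|\ls1/N$. Thus, for every $z$,
\[
\|\Psi_{ij}(z)\|\ls\frac1N\Big\|\int\frac{|\hat\beta(l,\cdot)|}{l^2+l'^2}\,dl\Big\|_2
\ls\frac1N\big\||l|\hat\beta\big\|_2 .
\]
In the last step we used that the kernel $|l|^{-1}(l^2+l'^2)^{-1}$ is bounded on $L^2(\bR^3)$, by
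the Schur test with the function $|l|^{-3/2}$. For the $2(n-2)$ overlapping pairs,
$\||l|\hat\beta\|_2\ls\|\kappa b\|$. For disjoint pairs, the derivative acts on the Fock variables
of $b$, and symmetry gives $\||l|\hat\beta\|_2\ls n^{-1/2}\|\kappa b\|$. Summing over the pairs
proves the claim.
\end{proof}

The part of $Y$ that creates a particle with the singular kernel $k_N$ is too rough for
Lemma \ref{lm:G}. We separate it, writing $Y=Y^{\rm s}+Y^{\rm r}$ with
\[
Y^{\rm s}_{x_1x_2}=\int\beta_{12}\,a^*_{x_3}\,dx_3,\qquad
\beta_{12}=-N^{3/2}(w_{13}+w_{23})\,\ph^{\otimes3}.
\]
Here $w_{ij}=w(x_i-x_j)$, and similarly for $f_{ij}$ and $V_{ij}=V_N(x_i-x_j)$. The functions
$\beta_{13},\beta_{23}$ are obtained by permutation. We cancel $Y^{\rm s}$ by solving a three-body
problem. Below, $\Delta$ and $\nabla$ without index act on all variables.

\begin{lemma}\label{lm:tau}
There is a symmetric function $\tau\in H^2(\bR^9)$, differentiable in time, such that
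\[
-\Delta\tau+\sum_{i<j}V_{ij}(\tau+\beta_{ij})=\epsilon,\qquad
V_{12}(\tau+\beta_{12})=V_{12}f_{12}\beta_{12}+\nu,
\]
where
\[
\|\tau\|_2+\|\dot\tau\|_2+\|\epsilon\|_2+\sup_x\|\tau(x,\cdot)\|_2\ls N^{-1/2},\qquad
\|\nabla\tau\|_2\ls1,\qquad\int\|\nu^z\|_2\,dz\ls N^{-1}.
\]
Here $\nu^z$ is the restriction of $\nu$ to $x_1-x_2=z$.
\end{lemma}
\begin{proof}
Let $H^{(3)}=-\Delta+\sum_{i<j}V_{ij}$ on $L^2(\bR^9)$. We define
\[
h=f_{12}f_{13}f_{23}-1+w_{12}+w_{13}+w_{23}
=w_{12}w_{13}+w_{12}w_{23}+w_{13}w_{23}-w_{12}w_{13}w_{23},
\]
\[
S=2\sum_{\rm cyc}f_{23}\,\nabla_1f_{12}\cdot\nabla_1f_{13},\qquad
\rho=(H^{(3)}+1)^{-1}\big(S\ph^{\otimes3}\big),\qquad
\tau=N^{3/2}\big(h\ph^{\otimes3}+\rho\big).
\]
The functions $h$ and $S$ are translation invariant, and we take their norms on $\bR^6$. By
Lemma \ref{lm:f},
\[
\|h\|_2\ls N^{-2},\qquad\|\nabla h\|_2\ls N^{-3/2},
\]
\[
\|S\|_{4/3}\ls N^{-2},\qquad\|S\|_{8/5}\ls N^{-7/4},\qquad\|S\|_2\ls N^{-1}.
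\]

We first estimate $\rho$. We use the coordinates $z=x_1-x_2$, $z'=x_3-(x_1+x_2)/2$ and the centre
of mass. Let $\bar\rho(z,z')$ be the norm of $\rho$ in $L^2\cap L^\infty$ of the centre of mass.
Since $V\ge0$,
\[
\bar\rho\ls\int_0^\infty e^{-s}\,e^{s(2\Delta_z+\frac32\Delta_{z'})}|S|\,ds .
\]
The same bound holds for $\dot\rho$. The heat semigroup maps $L^{4/3}(\bR^6)$ to $L^2(\bR^6)$ with
norm $\ls s^{-3/4}$, so $\|\bar\rho\|_2\ls N^{-2}$. For $r\le2$, it maps $L^r(\bR^6)$ to
$L^\infty_zL^2_{z'}$ with norm $\ls s^{3/4-3/r}$. Taking $r=2$ for $s<N^{-2}$ and $r=8/5$ for
$s>N^{-2}$, we find that $y(z)=\|\rho^z\|_2$ satisfies $\|y\|_\infty\ls N^{-3/2}$. Moreover,
$\|\nabla\rho\|_2^2\le\la\rho,S\ph^{\otimes3}\ra\ls N^{-3}$. This proves the bounds on $\tau$,
$\dot\tau$ and $\nabla\tau$.

For fixed $z$, the operator $H^{(3)}+2\Delta_z-V_{12}$ is non-negative in the remaining variables.
Kato's inequality for Hilbert space valued functions therefore gives
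\[
(-2\Delta+V_N)y(z)\le\|(S\ph^{\otimes3})^z\|_2
\]
in the sense of distributions. Testing with $\chi(Nz/R_0)$, we obtain
\[
\int V_Ny\ls N^{-1}\|y\|_\infty+N^{-3/2}\|S\|_2\ls N^{-5/2}.
\]
Since $h-w_{13}-w_{23}=f_{12}(w_{13}w_{23}-w_{13}-w_{23})$, we have
\[
\nu=N^{3/2}V_{12}\big(f_{12}w_{13}w_{23}\,\ph^{\otimes3}+\rho\big).
\]
The bound on $\nu$ follows, because $\int V_Nf\ls N^{-1}$ and $\|w\|_4^2\ls N^{-3/2}$.

Finally, with $u=N(-2\Delta+V_N)f$ as in Lemma \ref{lm:f}, a direct computation gives
\[
H^{(3)}h-\sum_{\rm cyc}V_{12}(w_{13}+w_{23})=\frac1N\sum_{\rm cyc}u_{12}(f_{13}f_{23}-1)-S .
\]
Hence
\[
N^{-3/2}\epsilon=\frac1N\sum_{\rm cyc}u_{12}(f_{13}f_{23}-1)\ph^{\otimes3}
-2\nabla h\cdot\nabla\ph^{\otimes3}-h\Delta\ph^{\otimes3}-\rho .
\]
The first, third and fourth terms have norm $\ls N^{-2}$. The second term is bounded by
$C\sum_{\rm cyc}(w_{13}+w_{23})|\nabla w_{12}|\,|(\nabla_1-\nabla_2)\ph^{\otimes3}|$. Since
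$|(\nabla_1-\nabla_2)\ph^{\otimes3}|\ls|x_1-x_2||\ph(x_3)|$ and $\||x|\nabla w\|_2\ls N^{-1}$, it
also has norm $\ls N^{-2}$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:corr}]
\emph{Step 1: bounds on $Y$ and $Z$.} By Lemma \ref{lm:k},
\[
\|d_x\zeta\|\ls\varpi(x)\|\cM^{1/2}\zeta\|,\qquad
\|(\nabla_xd_x)\zeta\|\ls\sqrt N\varpi(x)\|\cM^{1/2}\zeta\|,
\]
\[
\|\cK^{1/2}d_x\zeta\|\ls\varpi(x)\big(\|\cM^{1/2}\cK^{1/2}\zeta\|+\sqrt N\|\zeta\|\big),
\]
where $\varpi$ is bounded in $L^2\cap L^\infty$. Together with
$\int\|a_x\zeta\|^2dx=\|\cN^{1/2}\zeta\|^2$, the first bound gives
\begin{equation}\label{eq:YZ}
|Y\zeta|_*+|Y^{\rm r}\zeta|_*\ls\sqrt N\|\cM^{1/2}\zeta\|,\qquad|Z\zeta|_*\ls\|\cM\zeta\| .
\end{equation}
The same holds for the time derivatives of $Y,Y^{\rm r},Z$. Next, let
\[
[m]=\|\kappa m^0\|+N|m-m^0|_* .
\]
We have $[m]\ls|m|_*+|\nabla_xm|_*+|\nabla_ym|_*+|\cK^{1/2}m|_*$. The operator $Y^{\rm r}$
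involves only $a_x$ and the kernels $p$ and $\sigma-k_N$, which are bounded in $H^1(\bR^6)$. In
$Y$ and $Z$, a derivative falls at most once on a kernel $k_N$, at the cost of a factor $\sqrt N$.
We conclude that
\begin{equation}\label{eq:YZ1}
\begin{split}
[Y^{\rm r}\zeta]&\ls\sqrt N\|\cM^{1/2}\cL^{1/2}\zeta\|,\qquad
[Z\zeta]\ls\sqrt N\|\cM\cL^{1/2}\zeta\|,\\
[Y\zeta]&\ls\sqrt N\|\cM^{1/2}\cL^{1/2}\zeta\|+N\|\cM^{1/2}\zeta\| .
\end{split}
\end{equation}
The trace theorem in codimension three ($H^2\to H^{1/2}$) and the embedding
$H^2(\bR^3)\subset C^{1/2}$, applied in the variable $x-y$, give
\begin{equation}\label{eq:trace}
\|\kappa^{1/2}(aav)^0\|+\sqrt N\,|aav-(aav)^0|_*\ls\|\cM\cL v\| .
\end{equation}

\emph{Step 2: definition of $\cS_t$.} Let
$\bA(\tau)=\frac16\int\tau(x_1,x_2,x_3)a_{x_1}^*a_{x_2}^*a_{x_3}^*$. We set
\begin{align*}
m_1&=Y^{\rm r}v,& b_1&=m_1^0,&\zeta_1&=\bA(\tau)v+Gb_1,\\
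m_2&=aav+Zv+Y\zeta_1,& b_2&=\one(\kappa\le N)(aav)^0+(Zv+Y\zeta_1)^0,&\zeta_2&=Gb_2,
\end{align*}
as well as $b=b_1+b_2$ and $\cS_tv=\zeta=\zeta_1+\zeta_2$. From Lemmas \ref{lm:G} and \ref{lm:tau},
\eqref{eq:YZ} and \eqref{eq:trace}, we obtain in turn
\begin{equation}\label{eq:zeta}
\begin{split}
\|\zeta_1\|&\ls N^{-1/2}\|\cM^{3/2}v\|,\qquad
\|\cL^{1/2}\zeta_1\|\ls\|\cM^{3/2}v\|+N^{-1/2}\|\cM^{3/2}\cL^{1/2}v\|,\\
\|b_2\|&\ls\|\cM\cL v\|,\qquad\|\zeta_2\|\ls N^{-1}\|\cM^2\cL v\| .
\end{split}
\end{equation}
The operators $G$ and $\kappa$ do not depend on time. So the bounds on $\|\zeta_1\|$ and
$\|\zeta_2\|$ also hold for the time derivatives at fixed $v$. This proves \eqref{eq:S} and the
bound on $\cM^{3/2}\zeta$. Combining \eqref{eq:YZ1}, \eqref{eq:trace} and \eqref{eq:zeta}, we also
find, for $i=1,2$,
\begin{equation}\label{eq:b}
\|\kappa b_i\|+N|m_i-b_i|_*\ls\sqrt N\|\cM\cL v\|+\|\cM^{3/2}\cL v\| .
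\end{equation}

\emph{Step 3: the function $m$.} Let $(\tau^*v)(x,y)=\int\tau(x,y,x')a^*_{x'}v\,dx'$, and define
$\nu^*v$ in the same way. Lemma \ref{lm:tau} gives
$V_N(\tau^*v+Y^{\rm s}v)=V_NfY^{\rm s}v+\nu^*v$. Expanding $X=aa+Y^{\rm s}+Y^{\rm r}+Z$, we arrive
at the identity
\begin{equation}\label{eq:Q}
V_NX(v+\zeta)=Q+V_Nm,
\end{equation}
where $Q=V_Nf(Y^{\rm s}v+b)+\nu^*v$ and
\[
m=\big(aa\,\bA(\tau)v-\tau^*v\big)+\big(aaGb+wb\big)+(m_1-b_1)+(m_2-b_2)+Y\zeta_2+Z\zeta .
\]
The first bracket equals
\[
\bA(\tau)a_xa_yv+\frac12\int a^*_{x'}a^*_{y'}\big(\tau(x,x',y')a_y+\tau(y,x',y')a_x\big)v\,dx'dy' .
\]
By Lemma \ref{lm:tau} and \eqref{eq:trace}, its norm $|\cdot|_*$ is
$\ls N^{-1/2}\|\cM^{5/2}\cL v\|$. For the second bracket we use Lemma \ref{lm:G} and \eqref{eq:b}.
The remaining terms are covered by \eqref{eq:b}, \eqref{eq:YZ} and \eqref{eq:zeta}. Altogether,
\begin{equation}\label{eq:m}
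|m|_*\ls N^{-1/2}\|\cM^{5/2}\cL v\|+N^{-1}\|\cM^3\cL v\| .
\end{equation}

\emph{Step 4: the vector $e$.} The equation for $\tau$ and the definition of $G$ give
\[
\cK\zeta+\frac12\int a_x^*a_y^*\,Q=\bA(\epsilon)v+\bA(\tau)\cK v-Gb .
\]
We insert \eqref{eq:Q} into the definition of $\cW$, and we write
$X^*=a_x^*a_y^*+Y^*+Z^*$ in the term containing $Q$. This yields \eqref{eq:corr}, with
\[
e=\bA(\epsilon)v+\bA(\tau)\cK v-Gb
+\frac12\int\Big[Y^*(Q-V_NfYv)+Z^*Q-V_NfY^*Y\zeta\Big].
\]
Since $Q-V_NfYv=V_Nf(b_1-m_1+b_2)+\nu^*v$, the bounds \eqref{eq:YZ}, \eqref{eq:YZ1},
\eqref{eq:zeta} and Lemma \ref{lm:tau} imply
\[
\int\|(Q-V_NfYv)^z\|\,dz\ls N^{-1}\|\cM\cL v\|,\qquad
\int\|Q^z\|\,dz\ls N^{-1/2}\|\cM\cL v\| .
\]
We apply the adjoint form of \eqref{eq:YZ} for each fixed $z=x-y$. The three terms in the integral
then have total norm $\ls N^{-1/2}\|\cM^2\cL v\|+\|\cM\zeta\|$. The first three terms in $e$ have
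norm $\ls N^{-1/2}\|\cM^2\cL v\|$. Hence $\|e\|$ is also bounded by the right side of
\eqref{eq:m}. Inserting $\cM^{1/2}$ completes the proof.
\end{proof}

\section{Generator of fluctuation dynamics: proof of Prop.~\ref{prop:gen}}\label{sec:gen}

\emph{Step 1: completing the square.} Let $X^\circ=T_NXT_N^*$ and
$Y^\circ_{xy}=T_NY_{xy}T_N^*=\sqrt N(\ph(x)a_y+\ph(y)a_x)$. The operator
$W_t^*a_xa_yW_t=F+Y^\circ+a_xa_y$ equals $X^\circ+fF$. Therefore
\[
W_t^*a_x^*a_y^*a_xa_yW_t=X^{\circ*}X^\circ+f(2-f)|F|^2
+f\big(\bar F(Y^\circ+a_xa_y)+\hc\big).
\]
With \eqref{eq:dW} and \eqref{eq:GP}, we obtain
\begin{equation}\label{eq:WHW}
\begin{split}
W_t^*\cH_NW_t-iW_t^*\dot W_t={}&e_1-N\la\ph,i\dot\ph\ra+\mathbb H_N+T_N\cW T_N^*\\
&+\sqrt N\,\phi\big((\mu*|\ph|^2-8\pi\fa|\ph|^2)\ph\big).
\end{split}
\end{equation}
Here $e_1=N\|\nabla\ph\|_2^2+\frac12\int V_Nf(2-f)|F|^2$, and
\[
\mathbb H_N=\cK+d\Gamma(A_N)+\frac12\int\big(M_N(x,y)a_x^*a_y^*+\hc\big),
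\]
with
\[
A_N=\mu*|\ph|^2+\ph(x)\mu(x-y)\bar\ph(y),\qquad M_N=\mu(x-y)\ph(x)\ph(y).
\]
Let $A=16\pi\fa|\ph|^2$ and $M=8\pi\fa\ph^2$, as multiplication operators. The function $\mu\ge0$
is supported in $|x|\le R_0/N$ and has integral $8\pi\fa+O(1/N)$. So $A_N$ and $M_N$ are uniformly
bounded operators, and
\begin{equation}\label{eq:AM}
\|(A_N-A)g\|+\|(M_N-M)g\|\ls N^{-1}\|g\|_{H^1}.
\end{equation}
For the same reason, the last term in \eqref{eq:WHW} is $\phi(g)$ with $\|g\|\ls N^{-1/2}$. We
include it in $\cE$.

\emph{Step 2: the quadratic part.} Let $K=k_NJ$. Up to a real constant $e_2$, the operator
$T_N^*\mathbb H_NT_N-iT_N^*\dot T_N$ is quadratic, with symbol
\[
\Lambda_N=e^{-K}(i\Delta-iA_N-iM_NJ)e^K-e^{-K}\partial_te^K .
\]
By Lemma \ref{lm:k}, $[i\Delta,K]=i(M_N+R_N)J$ with a Hilbert-Schmidt operator $R_N$. Hence
\begin{equation}\label{eq:Lambda}
\Lambda_N=i\Delta+\int_0^1e^{-sK}\big(iM_NJ+iR_NJ-\dot K\big)e^{sK}ds
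-e^{-K}\big(iA_N+iM_NJ\big)e^K .
\end{equation}
Write $e^{\pm sK}=1+Kg_{\pm s}(K)$, with entire functions $g_{\pm s}$. The two terms $iM_NJ$ that
contain no factor $K$ cancel. Thus $\Lambda_N=i\Delta-iA_N+\Xi_N$. Each term of $\Xi_N$ is a
product of bounded functions of $K$ with one of the Hilbert-Schmidt operators
\[
iR_NJ,\quad\dot K,\quad iA_NK,\quad KiA_N,\quad iM_NJK,\quad KiM_NJ .
\]
We define $\Lambda=i\Delta-iA+\Xi$ by \eqref{eq:Lambda}, with $k_N,A_N,M_N,R_N$ replaced by
$k_t,A,M,R$. Let $\cK+\bB$ be the quadratic operator with symbol $\Lambda$. The operator $k_tJ$
preserves $H^2$, and its commutator with $i\Delta$ is $i(M+R)J$. Reversing the computation above
therefore proves i). The bounds on the sizes of $\bB$ and $\dot\bB$ follow from Lemmas \ref{lm:GP}
and \ref{lm:k}.

By \eqref{eq:AM} and $\|k_N\|_{H^1}\ls\sqrt N$, the operators $(A_N-A)k_N$ and $(M_N-M)\bar k_N$
have Hilbert-Schmidt norm $\ls N^{-1/2}$. The same holds for the products in the opposite order,
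by taking adjoints. With \eqref{eq:diff}, we conclude that
$\|\Xi_N-\Xi\|_{\rm HS}\ls N^{-1/2}$. Also, \eqref{eq:AM} gives
$\|d\Gamma(A_N-A)\zeta\|\ls N^{-1}\|\cL\zeta\|$. We include the quadratic operator with symbol
$\Lambda_N-\Lambda$ in $\cE$. It has bounded size, and both estimates on $\cE$ follow.

\emph{Step 3: the phase.} We define $\theta_N$ by $\dot\theta_N=e_1+e_2-N\la\ph,i\dot\ph\ra$ and
$\theta_N(0)=0$. Taking the vacuum expectation, we find
\[
e_2=\|\nabla_1\sigma\|_2^2+\mathrm{Re}\la M_N,(1+p)\sigma\ra+O(1).
\]
The operators $\sigma-k_N$ and $p\sigma$ are bounded in trace norm, the kernel $\sigma-k_N$ is
bounded in $H^1$, and $\Delta_1k_N$ and $M_N$ are bounded operators. Moreover,
$\|\nabla_1k_N\|_2^2=-\frac12\la k_N,M_N+R_N\ra$. Hence
\[
e_2=\tfrac12\la k_N,M_N\ra+O(1)=-\frac12\int V_Nfw|F|^2+O(1).
\]
Since $2-f-w=1$, we obtain
$e_1+e_2=N\|\nabla\ph\|_2^2+\frac12\int V_Nf|F|^2+O(1)=E_N+O(1)$. \qed

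\appendix
\section{Properties of $f$, $\ph_t$ and $k_{N,t}$}

\begin{lemma}\label{lm:f}
We have $0\le w\le1$ and $\int\mu=8\pi\fa(V)$. For $|x|\le1$, $w=(8\pi|\cdot|)^{-1}*V_Nf$. For
$|x|\ge R_0/N$, $Nw(x)=\fa(V)\chi(x)/|x|$. The function $u=N(-2\Delta+V_N)f$ is bounded and
supported in $1\le|x|\le2$. Moreover,
\[
w(x)+|x||\nabla w(x)|\ls\frac{\one(|x|\le2)}{1+N|x|}.
\]
In particular, $\|w\|_2+\|\nabla w\|_{4/3}\ls N^{-1}$, $\|w\|_4\ls N^{-3/4}$, and
$\|\nabla w\|_r\ls N^{1-3/r}$ for $3/2<r<3$.
\end{lemma}
\begin{proof}
The function $rf_0(r)$ is convex, vanishes at $r=0$ and equals $r-\fa(V)$ for $r\ge R_0$. Thus
$0\le f_0\le1$ and $0\le f_0'\le1/r$. The scattering equation gives
$1-f_0=(8\pi|\cdot|)^{-1}*Vf_0$ and $\int Vf_0=8\pi\fa(V)$. All claims follow by scaling, since
$\fa(V)\le R_0$.
\end{proof}

\begin{lemma}\label{lm:GP}
We have $\|\ph_t\|_{H^4}+\|\dot\ph_t\|_{H^2}+\|\ddot\ph_t\|_2\ls1$, uniformly in $t$. Moreover,
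$\|\dot\ph_t\|_\infty\ls\lambda_t\ls1$ and $\int_\bR\lambda_t^2\,dt<\infty$.
\end{lemma}
\begin{proof}
We use the following consequence of energy-space scattering \cite{GV}, \cite[Chapter 3]{T}: every
$H^1$-solution of the defocusing cubic equation on $\bR^3$ is global and belongs to
$L^2(\bR;W^{1,6})$. In particular, $\|\ph_t\|_\infty^2$ is integrable in time. The inequality
$\||\ph|^2\ph\|_{H^4}\ls\|\ph\|_\infty^2\|\ph\|_{H^4}$ and Gr\"onwall's lemma then bound
$\|\ph_t\|_{H^4}$ uniformly. They also show that $|\ph_t|^2\ph_t\in L^1(\bR;H^4)$. The endpoint
Strichartz estimate gives $\ph_t\in L^2(\bR;W^{4,6})\subset L^2(\bR;W^{2,\infty})$. The bounds on
time derivatives follow from \eqref{eq:GP}.
\end{proof}

\begin{lemma}\label{lm:k}
Let $M_N$ and $M$ be as in Section \ref{sec:gen}. Then
\[
(\Delta_1+\Delta_2)k_N=M_N+R_N,\qquad(\Delta_1+\Delta_2)k_t=M+R,
\]
where $R_N,R\in L^2(\bR^6)$, and the following bounds hold.
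\begin{itemize}
\item[i)] The $L^2$-norms of $k_t,\dot k_t,\ddot k_t,R,\dot R$ are $\ls\lambda_t$, and
\begin{equation}\label{eq:diff}
\|k_N-k_t\|_2+\|\dot k_N-\dot k_t\|_2+\|R_N-R\|_2\ls N^{-1/2}.
\end{equation}
For $k\in\{k_t,k_N\}$, we have $\|\nabla_1k\|_\op+\|\Delta_1k\|_\op\ls1$.
\item[ii)] Let $\varpi=|\ph|+|\nabla\ph|+|\dot\ph|$. For $k\in\{k_N,p,\sigma\}$, we have
\[
\|k(x,\cdot)\|_2+\|\dot k(x,\cdot)\|_2\ls\varpi(x),\qquad
\|(\nabla_{1,2}k)(x,\cdot)\|_2\ls\sqrt N\varpi(x).
\]
\item[iii)] With $\sigma'=\sigma-k_N$, we have $\|p\|_{H^1}+\|\sigma'\|_{H^1}\ls1$ and
\[
|\sigma'(x,y)|+|\dot\sigma'(x,y)|+N^{-1/2}|\nabla\sigma'(x,y)|\ls\varpi(x)\varpi(y).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Since $-2N\Delta w=\mu-u$, we have
\[
R_N=-\big[u+2N\nabla w\cdot(\nabla_1-\nabla_2)+Nw(\Delta_1+\Delta_2)\big]\,\ph\otimes\ph .
\]
The same formula gives $R$, with $Nw$ replaced by $\fa\chi/|x|$ and $u$ by $\fa u/\fa(V)$. On
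$\{x-y=z\}$, the function $(\nabla_1-\nabla_2)\ph\otimes\ph$ and its time derivative have
$L^2$-norm $\ls\lambda_t|z|$, because they vanish at $z=0$. Moreover, for $j=0,1$,
Lemma \ref{lm:f} gives
\[
\big|\nabla^j\big(Nw-\fa\chi/|x|\big)\big|\ls|x|^{-1-j}
\big(\one(|x|\le R_0/N)+N^{-1}\one(|x|\le2)\big).
\]
With Lemma \ref{lm:GP}, this proves the $L^2$-bounds in i). The operator bounds hold because $Nw$,
$N\nabla w$ and $N\Delta w$, as well as their limits, are measures of bounded total mass.

For $k_N$, part ii) follows from $\|Nw\|_2\ls1$ and $\|N\nabla w\|_2\ls\sqrt N$. The power series
of $e^{k_NJ}$ shows that $p=k_NG_1\bar k_N$ and $\sigma'=k_NG_2k_N$, where $G_1$, $G_2$ and their
time derivatives are bounded operators. A derivative falls on one of the two outer factors. We
estimate that factor either by ii) or in operator norm by i). This gives the remaining bounds.
\end{proof}

\end{document}
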